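# Linear decay rates in models with destructive interference

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the localisation length of the Anderson model on $\mathbb Z^d$ is well defined in every dimension. For potentials with a bounded density, at any disorder and almost every energy, the logarithm of the Green's function obeys a shape theorem. Almost surely, every eigenfunction decays at exactly the resulting rate in every direction. We also obtain the free energy and a shape theorem for directed paths with signed or complex weights whose law may have atoms, including the $\pm1$ model of Nguyen, Spivak and Shklovskii. In both models cancellations destroy subadditivity. We recover it approximately by anti-concentration estimates and, for the directed free energy, by adapting the restart argument of Birkner, Callegaro and Černý for non-monotone population models.

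## 1 Introduction and main results

This paper proves that certain random amplitudes, given by sums of terms of either sign, grow or decay at a deterministic exponential rate. The main example is the Green's function of the Anderson model at energies inside the spectrum, where the rate is the inverse localisation length. The second is the sum over directed paths with random signs or phases. The proofs are subadditive. Their essential step is to show that a large contribution passing through an intermediate point is unlikely to be cancelled by all the others.

When all terms are positive, this difficulty does not arise. Restricting a sum to the paths through a given point makes it smaller, and subadditive ergodic theory [Kin73] applies. This gives the directional decay of the Green's function for non-negative potentials, that is, at or below the bottom of the spectrum [Zer98], and the free energy of directed polymers [CSY03].

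For signed sums, exact rates are available in special geometries. On $\mathbb Z$, transfer matrices show that eigenfunctions decay at the Lyapunov exponent [CS83]. On strips, Goldsheid and Sodin [GS22] obtained lower bounds towards the analogous statement. On trees, the Green's function factorises along the unique path [AW15], and the free energy with complex weights was computed in [DES93].

On $\mathbb Z^d$, $d\ge2$, neither structure is present. Multiscale analysis [FS83] and fractional moments [AM93] give exponential upper bounds, but do not identify a rate. In the physics literature, the existence of a rate is built into the definition of the localisation length [KM93], and the fluctuations around it are studied numerically [SOP07]. The same is true of the directed model, introduced in [NSS85] to describe tunnelling through a strongly disordered medium; see also [MK92]. To our knowledge, existence has not been proved for either model.

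An analogous obstacle occurs for populations with local competition, where additional particles can slow down a front. Birkner, Callegaro and Černý [BCC26] overcame it in three steps. They find many usable blocks near the front. They compare the process with a restarted copy driven by shifted noise, repeating a local attempt until it succeeds. Finally, they pass the resulting approximate subadditivity to an argument of Hammersley [Ham74]. We carry this scheme over to the free energy of the directed model.

We begin with the Anderson model, the operator on $\ell^2(\mathbb Z^d)$ given by
$$(H\psi)(x)=-\sum_{y\sim x}\psi(y)+V_x\psi(x).$$

**Assumption 1.** The variables $V_x$ are i.i.d. and real, with a bounded density $\varrho$, and $\mathbb E|V_0|^{\alpha}<\infty$ for some $\alpha>0$.

For $\operatorname{Im}\zeta>0$ let $G_\zeta(x,y)=\langle\delta_x,(H-\zeta)^{-1}\delta_y\rangle$. We call $E\in\mathbb R$ *admissible* if, almost surely, all the limits $G_E(x,y)=\lim_{\eta\downarrow0}G_{E+i\eta}(x,y)$ exist and are finite. Borel transforms have boundary values almost everywhere, so by Fubini's theorem Lebesgue-almost every $E$ is admissible. Throughout, $|x|$ is the $\ell^1$-norm of $x$.

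**Theorem 1.1.** *Under Assumption 1, for every admissible $E$ there is a deterministic function $\gamma_E:\mathbb R^d\to[0,\infty)$, which is either a norm or identically zero, such that*
$$\lim_{|x|\to\infty}\frac{\log|G_E(0,x)|+\gamma_E(x)}{|x|}=0\qquad\text{almost surely.}$$

The same function describes all eigenfunctions, although their energies are random.

**Theorem 1.2.** *Under Assumption 1, the following holds almost surely. If $H\psi=E\psi$ with $0\ne\psi\in\ell^2(\mathbb Z^d)$, then $E$ is admissible, $\psi$ vanishes nowhere, and*
$$\log|\psi(x)|=-\gamma_E(x)+o(|x|)\qquad\text{as }|x|\to\infty .$$

Neither theorem restricts the strength of the disorder. Whenever $\mathbb E|G_E(0,x)|^s\le Ce^{-m|x|}$ for some $s,m>0$, as is the case at large disorder [AM93], Markov's inequality gives $\gamma_E(x)\ge m|x|/s$. Then $1/\gamma_E(\xi)$ is a finite localisation length in the direction $\xi$.

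For the directed model we assume no regularity of the disorder.

**Assumption 2.** We have $d\ge2$. The weights $\omega_x$, $x\in\mathbb Z^d$, are i.i.d., complex and not almost surely constant, and $K^{-1}\le|\omega_x|\le K$ for some $K<\infty$.

For $x\ne y$ put
$$Z(x,y)=\sum_{x=x_0,x_1,\dots,x_n=y}\omega_{x_1}\cdots\omega_{x_{n-1}},$$
where the sum runs over paths with steps in $\{e_1,\dots,e_d\}$. The largest amplitude and the partition function at distance $n\ge1$ are
$$M_n=\max_{|y|=n}|Z(0,y)|,\qquad S_n=\sum_{|y|=n}Z(0,y)\,\omega_y .$$
For weights $\pm1$, both $Z(0,y)$ and $S_n$ can vanish with positive probability.

**Theorem 1.3.** *Let Assumption 2 hold.*

*(a) There is $f\in\mathbb R$ such that $n^{-1}\log M_n\to f$ almost surely and $n^{-1}\log|S_n|\to f$ in probability.*

*(b) There is a concave function $g:(0,\infty)^d\to\mathbb R$, homogeneous of degree one, such that $|x|^{-1}\log|Z(0,x)|\to g(\xi)$ in probability whenever $|x|\to\infty$ and $x/|x|\to\xi\in(0,\infty)^d$.*

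All three theorems rest on approximate subadditivity. Write $\mathbf 1=(1,\dots,1)$ and
$$\tau_n=n\log(dK)-\log M_n .$$
Since $M_1=1$, $M_{n+1}\le dKM_n$ and $M_n\ge|Z(0,ne_1)|\ge K^{-n}$, the sequence $\tau_n$ is non-decreasing and $0\le\tau_n\le Cn$.

**Theorem 1.4.** *Let Assumption 2 hold in (a) and (b), and Assumption 1 in (c).*

*(a) For all $n,r\ge1$ there are copies $\tilde\tau_n,\tilde\tau_r',\tilde\tau_{n+r}$ of $\tau_n,\tau_r,\tau_{n+r}$ and a variable $\Delta\ge0$ on one probability space such that $\tilde\tau_n$ and $\tilde\tau_r'$ are independent and*
$$\tilde\tau_{n+r}\le\tilde\tau_n+\tilde\tau_r'+\Delta,\qquad\mathbb E\Delta^2\le C(n+r)^{17/9}.$$

*(b) There is $\ell_0$ such that for all integers $\ell\ge\ell_0$ and $x,y\in\mathbb N_0^d\setminus\{0\}$, with $x'=x+2\ell\mathbf 1$,*
$$\mathbb P\Big(|Z(0,x'+y)|<e^{-3\ell\log^3\ell}\,|Z(0,x)|\,|Z(x',x'+y)|\Big)\le\ell^{-1/4}.$$

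*(c) For admissible $E$, all $x,y,z\in\mathbb Z^d$ and all $\varepsilon>0$,*
$$\mathbb P\big(|G_E(x,z)|<\varepsilon\,|G_E(x,y)|\,|G_E(y,z)|\big)\le8\|\varrho\|_\infty\,\varepsilon .$$

Part (a) is the counterpart of [BCC26, Theorem 1.6]. The site of largest amplitude takes the place of the front, and the restarted copy is driven by the weights shifted to a site of nearly maximal amplitude. The local attempts are of a different kind. In [BCC26] an attempt makes two configurations agree, whereas here it prevents a cancellation. With atoms in the disorder, many attempts are needed, and preparing them is the main work. With a density, averaging over the potential at the intermediate point gives (c).

**Organisation of the paper.** Section 2 shows that one large amplitude in the directed model produces many large amplitudes at prescribed places. Section 3 proves Theorem 1.4. Theorems 1.1, 1.2 and 1.3 are deduced in Sections 4, 5 and 6, and Section 7 lists open questions. The results on the Anderson model use only Sections 3.3, 4 and 5.

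**Additional notation.** The *level* of $x\in\mathbb Z^d$ is $\lambda(x)=\sum_ix_i$, and $L_t=\{x:\lambda(x)=t\}$. We write $t^+=\max\{t,0\}$. Unnumbered constants $c,C\in(0,\infty)$ can differ between occurrences. They may depend on $d$, on the law of the disorder and on $E$.

## 2 Spreading of large amplitudes

This section works under Assumption 2. Its outcome, Proposition 2.3, plays the part of [BCC26, Proposition 3.1].

For $\lambda(x)\ge1$ let $u(x)=Z(0,x)$. Let $\mathcal F_t$ be generated by the weights on levels strictly below $t$. The restriction of $u$ to $L_t$ is $\mathcal F_t$-measurable, and
$$u(y)=\sum_{i=1}^d\omega_{y-e_i}\,u(y-e_i),\qquad\lambda(y)\ge2.\tag{2.1}$$
As the weights are not constant, there are $\delta,p\in(0,1)$ with
$$\mathbb P(|\omega_0-\zeta|\ge\delta)\ge p\qquad\text{for all }\zeta\in\mathbb C.\tag{2.2}$$
Hence, for $\lambda(x)\ge1$ and every $i$,
$$\mathbb P\big(|u(x+e_i)|\ge\delta|u(x)|\ \big|\ \omega_y,\,y\ne x\big)\ge p.\tag{2.3}$$

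### 2.1 Single steps

An amplitude can be cancelled only by a neighbour of comparable size, and we can then continue from that neighbour. To record this, call $y$ an *$(i,m)$-move* from $x$ if
$$y=x+e_i+\sum_{r=1}^{k}(e_i-e_{j_r})\qquad\text{for some }0\le k<m\text{ and }j_r\ne i.$$
Then $\lambda(y)=\lambda(x)+1$ and $|y-x|\le2m$. Set $c_1=(2dK^2)^{-1}$ and $c_0=\delta c_1$. We call $x$ *$m$-open* if for every $i$ there is an $(i,m)$-move $y$ from $x$ with $|u(y)|\ge c_0^m|u(x)|$.

**Lemma 2.1.** *For $t,m\ge1$ and $x\in L_t$,*
$$\mathbb P(x\text{ is not }m\text{-open}\mid\mathcal F_t)\le d(1-p)^m.$$

*Proof.* Fix $i$. Let $x^0=x$, and let $x^{r+1}$ maximise $|u|$ among the sites $x^r+e_i-e_j$, $j\ne i$. Ties are broken by a fixed rule, here and below. This sequence is $\mathcal F_t$-measurable, and $y^r=x^r+e_i$ is an $(i,m)$-move from $x$ for $r<m$.

Suppose that $|u(x^{r+1})|\le c_1|u(x^r)|$ for some $r<m$, and take the first such $r$. By (2.1),
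$$|u(y^r)|\ge\big(K^{-1}-dKc_1\big)|u(x^r)|\ge\frac{c_1^r}{2K}|u(x)|\ge c_0^m|u(x)|.$$

Otherwise $|u(x^{r+1})|\ge c_1^m|u(x)|$ for all $r<m$. A suitable move then exists unless all the events
$$B_r=\{|u(y^r)|<\delta|u(x^{r+1})|\},\qquad r<m,$$
occur. The sites of $L_t$ which enter (2.1) for $y^0,\dots,y^{r-1}$ have $i$-th coordinate at most $x_i+r$, while that of $x^{r+1}$ is $x_i+r+1$. So $B_0,\dots,B_{r-1}$ do not depend on $\omega_{x^{r+1}}$. Since $y^r=x^{r+1}+e_j$ for some $j$, (2.3) gives $\mathbb P(\bigcap_{r<m}B_r\mid\mathcal F_t)\le(1-p)^m$. Summing over $i$ finishes the proof. ∎

We cannot choose which move is available, but the choice of $i$ is enough to steer. Given a target $z$, let $\phi(x)$ be the Euclidean length of the projection of $z-x$ orthogonal to $\mathbf 1$. An *$m$-move towards $z$* is an $(i,m)$-move from $x$ for which $i$ maximises $(z-x)_i$.

**Lemma 2.2.** *Any sequence of at least $2d\phi(x)$ successive $m$-moves towards $z$, started at $x$, ends at a site where $\phi\le5dm^2$.*

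*Proof.* Let $w$ be the projection of $z-x$, and let $w_i$ be its largest coordinate. Since $\sum_jw_j=0$,
$$\phi(x)^2\le\sum_j(w_i-w_j)^2\le\Big(\sum_j(w_i-w_j)\Big)^2=d^2w_i^2 .$$
Every $(i,m)$-move $y$ satisfies $w\cdot(y-x)\ge w_i$. Therefore
$$\phi(y)^2\le\phi(x)^2-\tfrac2d\phi(x)+4m^2.$$
If $\phi(x)\ge4dm^2$, this gives $\phi(y)\le\phi(x)-1/(2d)$. In all cases $\phi(y)\le\phi(x)+2m$. So $\phi$ falls below $4dm^2$ within $2d\phi(x)$ moves, and afterwards it never exceeds $4dm^2+2m\le5dm^2$. ∎

### 2.2 Reaching many prescribed sites

**Proposition 2.3.** *The following holds for all large $\ell$, uniformly in $t\ge1$ and $x\in L_t$. Let $A\subset L_{t+d\ell}$ consist of at least $\ell^{1/2}$ sites, all within distance $\ell/4$ of $x+\ell\mathbf 1$ and at mutual distances at least $\ell^{1/10}$. Then, with conditional probability at least $1-1/\ell$ given $\mathcal F_t$, at least $\ell^{-1/10}|A|$ sites $z\in A$ satisfy*
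$$|u(z)|\ge e^{-\ell\log^3\ell}\,|u(x)|.\tag{2.4}$$

*Proof.* We approach each target in three stages. The first succeeds for all targets at once. The other two are so short that different targets give independent attempts. Put
$$m=\lceil\log^2\ell\rceil,\quad\bar m=\lceil(\log\log\ell)^2\rceil,\quad s_2=10d^2m^2,\quad s_3=5d^2\bar m^2,\quad s_1=d\ell-s_2-s_3 .$$

**Step 1.** Consider the event that all sites on the levels $t,\dots,t+s_1-1$ within distance $2md\ell$ of $x$ are $m$-open. It belongs to $\mathcal F_{t+s_1}$, and by Lemma 2.1 its conditional probability is at least $1-\ell^{-2}$. We work on this event.

For each target $z\in A$ we have $\phi(x)\le\ell/4$, and $s_1\ge d\ell/2$. By Lemma 2.2, there is an $\mathcal F_{t+s_1}$-measurable site $x_z\in L_{t+s_1}$ with $\phi(x_z)\le5dm^2$ and $|u(x_z)|\ge c_0^{ms_1}|u(x)|$.

**Step 2.** From $x_z$, make $s_2$ successive $\bar m$-moves towards $z$, each retaining at least a fraction $c_0^{\bar m}$ of the amplitude. This is possible as long as the current site is $\bar m$-open. The conditional probability of failure is thus at most $s_2d(1-p)^{\bar m}\le1/2$.

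On success we reach a site $y$ with $\lambda(z-y)=s_3$ and $\phi(y)\le5d\bar m^2=s_3/d$. In particular, all coordinates of $z-y$ are non-negative.

**Step 3.** Follow a directed path from $y$ to $z$, chosen by a fixed rule. By (2.3), with conditional probability at least $p^{s_3}$, each step retains at least a fraction $\delta$ of the amplitude.

If all steps succeed, then $|u(z)|\ge c_0^{md\ell}|u(x)|$, which implies (2.4). Given $\mathcal F_{t+s_1}$, the probability of (2.4) is therefore at least $p^{s_3}/2\ge2\ell^{-1/10}$.

Given $\mathcal F_{t+s_1}$, the value $u(z)$ depends only on weights within distance $s_2+s_3<\ell^{1/10}/2$ of $z$. So the events (2.4), $z\in A$, are conditionally independent. By Chernoff's bound, fewer than $\ell^{-1/10}|A|$ of them occur with probability at most $\exp(-c\ell^{2/5})$. ∎

We will apply the proposition to the set
$$A_\ell(x)=\big\{x+\ell\mathbf 1+j\lceil\ell^{1/10}\rceil(e_1-e_2):0\le j<\ell^{4/5}\big\}\tag{2.5}$$
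and to its subsets. For $A=A_\ell(x)$ it yields at least $\ell^{7/10}$ sites.

## 3 Proof of Theorem 1.4

We first state the estimate which combines many attempts on one level. We then construct the restarted copies, and finally treat the Green's function.

### 3.1 Many attempts on one level

We use Kleitman's form of the Littlewood–Offord inequality [Kle70]. If $s$ vectors in a Hilbert space have norm at least $a$, then at most $\binom{s}{\lfloor s/2\rfloor}$ of their $2^s$ subset sums lie in any given open ball of diameter $a$. Bounds of this type also replace a density in the work on Bernoulli potentials [BK05, DS20].

**Lemma 3.1.** *Let $(a_v)$ be finitely many vectors in a complex Hilbert space, at least $s$ of which have norm at least $a>0$. Then*
$$\mathbb P\Big(\Big\|\sum_v\omega_va_v\Big\|<\delta a/2\Big)\le Cs^{-1/2}.$$

*Proof.* Generate $\omega_v$ by choosing, with a fair coin, one of two independent copies $\omega_v^0,\omega_v^1$. By (2.2), with probability at least $1-e^{-cs}$, at least $ps/2$ of the vectors $(\omega_v^1-\omega_v^0)a_v$ have norm at least $\delta a$. Condition on the copies and on the coins of the other vectors, and apply Kleitman's inequality. ∎

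### 3.2 The shifted restart

*Proof of Theorem 1.4(a).* The statement is symmetric in $n$ and $r$, and trivial for bounded $n+r$. So let $n\ge r$, with $n$ large.

Put $k=\lceil n^{1/3}\rceil$, and let $y_1,\dots,y_k$ be the sites of $L_n\cap\mathbb N_0^d$ with the largest values of $|u|$. Apply Proposition 2.3 with $\ell=\lfloor\sqrt n\rfloor$, $t=n-d\ell$, the site $x\in L_t$ at which $|u|$ is maximal, and $A=A_\ell(x)$. This is allowed because $x$ is $\mathcal F_t$-measurable. Since $M_n\le(dK)^{d\ell}M_t$ and $\ell^{7/10}\ge k$, we obtain
$$\mathbb P\Big(\min_{j\le k}|u(y_j)|\ge e^{-n^{2/3}}M_n\Big)\ge1-Cn^{-1/2}.\tag{3.1}$$

For $y\in L_n$ let $b_y$ be the vector $(Z(y,z))_{z\in L_{n+r}}$. Take $J$ uniform on $\{1,\dots,k\}$ and independent of the weights. The restarted copy is the model driven by the shifted weights $\omega_{y_J+\,\cdot}$. Its largest amplitude after $r$ steps is
$$M'=\|b_{y_J}\|_\infty .$$
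The vectors $b_y$ use only weights on levels above $n$. Hence, given $\mathcal F_n$ and $J$, the variable $M'$ has the law of $M_r$. In particular it is independent of $M_n$.

To compare the copy with the original, write
$$u|_{L_{n+r}}=\sum_{y\in L_n}\omega_y\,u(y)\,b_y .$$
The weights on $L_n$ are independent of $J$, of $u|_{L_n}$ and of the vectors $b_y$. Let $s=\lceil k^{2/3}\rceil$. As $J$ is uniform, with probability at least $1-k^{-1/3}$ there are at least $s$ indices $j$ with $\|b_{y_j}\|_\infty\ge M'$. By (3.1) and Lemma 3.1 in $\ell^2(L_{n+r})$,
$$\big\|u|_{L_{n+r}}\big\|_2\ge\tfrac\delta2\,e^{-n^{2/3}}M_nM'$$
outside an event of probability $Cn^{-1/9}$. The left-hand side is at most $(2n+1)^{d/2}M_{n+r}$.

It follows that $\Delta=(\log M_n+\log M'-\log M_{n+r})^+$ exceeds $2n^{2/3}$ with probability at most $Cn^{-1/9}$. Since always $\Delta\le Cn$, we get $\mathbb E\Delta^2\le Cn^{17/9}$. The claim holds with $\tilde\tau_n=\tau_n$, $\tilde\tau_{n+r}=\tau_{n+r}$ and $\tilde\tau_r'=r\log(dK)-\log M'$. ∎

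*Proof of Theorem 1.4(b).* Here large amplitudes are spread from both ends, and we make them meet. Let $z=x'+y$, $t=\lambda(x)+d\ell$ and $w(v)=Z(v,z)$. Then
$$Z(0,z)=\sum_{v\in L_t}u(v)\,\omega_v\,w(v).$$
The three families $u|_{L_t}$, $\omega|_{L_t}$ and $w|_{L_t}$ use the weights below, on and above level $t$, respectively.

The reflection $v\mapsto z-v$ turns $w$ into a copy of $u$. Apply Proposition 2.3 to this copy. With probability at least $1-1/\ell$, the set
$$A=\big\{v\in A_\ell(x):|w(v)|\ge e^{-\ell\log^3\ell}|w(x')|\big\}$$
has at least $\ell^{7/10}$ elements. Now condition on the weights above level $t$ and apply Proposition 2.3 to $u$, $x$ and $A$. With total probability at least $1-2/\ell$, at least $\ell^{3/5}$ sites $v\in L_t$ satisfy
$$|u(v)w(v)|\ge e^{-2\ell\log^3\ell}\,|u(x)w(x')|.$$
If $u(x)w(x')=0$, the event in (b) does not occur. Otherwise we apply Lemma 3.1 to the weights on $L_t$. The probability in (b) is thus at most $2/\ell+C\ell^{-3/10}\le\ell^{-1/4}$. ∎

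### 3.3 The Green's function

For $\Lambda\subset\mathbb Z^d$ let $H^\Lambda$ be the restriction of $H$ to $\ell^2(\Lambda)$. Let $G^\Lambda_\zeta$ be its Green's function, extended by zero outside $\Lambda\times\Lambda$. It is symmetric in its two arguments.

Fix $\operatorname{Im}\zeta>0$ and $y\in\Lambda$, and put $\Lambda'=\Lambda\setminus\{y\}$. The Schur complement formula reads
$$G^\Lambda_\zeta(x,z)=G^{\Lambda'}_\zeta(x,z)+\frac{a_\zeta(x)\,a_\zeta(z)}{V_y-\sigma},\tag{3.2}$$
where
$$a_\zeta(y)=1,\qquad a_\zeta(x)=\sum_{y'\sim y}G^{\Lambda'}_\zeta(x,y')\ \ (x\ne y),\qquad\sigma=\zeta+\sum_{y',y''\sim y}G^{\Lambda'}_\zeta(y',y'').$$
None of $G^{\Lambda'}_\zeta$, $a_\zeta$ and $\sigma$ depends on $V_y$.

*Proof of Theorem 1.4(c).* We prove the bound for every $G^\Lambda_\zeta$. Since the inequality defining the event is strict, the statement for $G_E$ then follows from Fatou's lemma.

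Condition on all potentials except $V_y$. Put $w=V_y-\sigma$, $b=a_\zeta(x)a_\zeta(z)$ and $h=G^{\Lambda'}_\zeta(x,z)$. By (3.2),
$$G^\Lambda_\zeta(x,z)=h+b/w,\qquad G^\Lambda_\zeta(x,y)\,G^\Lambda_\zeta(y,z)=b/w^2.$$
The event is empty if $b=0$. Otherwise it reads $|w(1+hw/b)|<\varepsilon$.

If $h=0$, this means $|w|<\varepsilon$. If $h\ne0$, it means $|w|\,|w-w_0|<\varepsilon|w_0|$, where $w_0=-b/h$. One of the two factors on the left is at least $|w_0|/2$, so the other is less than $2\varepsilon$. In either case $V_y$ lies in a fixed set of Lebesgue measure at most $8\varepsilon$. ∎

## 4 Proof of Theorem 1.1

Fix an admissible $E$ and set $T(x,y)=-\log|G_E(x,y)|$. By Theorem 1.4(c), $T$ satisfies a triangle inequality with a random error. We control $T$ on single edges, add up the errors along chains, and then use an ergodic argument which tolerates them.

### 4.1 Local estimates

Part (a) of the next lemma is the standard bound from [AM93]. We include its short derivation.

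**Lemma 4.1.** *Uniformly in $\zeta=E+i\eta$ with $0<\eta\le1$:*

*(a) $\mathbb P(|G^\Lambda_\zeta(x,y)|>t)\le C/t$ for all $\Lambda$, $x$, $y$ and $t>0$;*

*(b) $\mathbb P(|G_\zeta(x,y)|<\varepsilon)\le C\varepsilon^{c}$ for $x\sim y$ and $\varepsilon>0$.*

*Proof.* (a) For $x=y$ the bound is immediate from (3.2). In general, $|G^\Lambda_\zeta(x,y)|>t$ implies
$$|G^\Lambda_\zeta(x,x)|>t\qquad\text{or}\qquad|G^\Lambda_\zeta(x,x)|<t^{-1}|G^\Lambda_\zeta(x,y)|^2.$$
The second event has probability at most $C/t$ by Section 3.3 with $z=x$.

(b) Let $N$ be the set of sites other than $x,y$ which are adjacent to $x$ or $y$, and let $B=N\cup\{x,y\}$. The restriction of $G_\zeta$ to $B\times B$ is the inverse of the matrix $Q=H^B-\zeta-\Sigma$, where
$$\Sigma(v,v')=\sum_{w\sim v,\ w'\sim v'}G^{B^c}_\zeta(w,w').$$
The matrix $\Sigma$ does not depend on the potentials in $B$, and it vanishes outside $N\times N$.

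By Cramer's rule, $|G_\zeta(x,y)|=|P|/|\det Q|$, where $P$ is the minor of $Q$ without row $y$ and column $x$. This minor is affine in each $V_v$, $v\in N$. The coefficient of $\prod_{v\in N}V_v$ has modulus $|Q(x,y)|=1$.

If $P_0,P_1$ do not depend on $V_v$, then $\mathbb P(|V_vP_1+P_0|<\theta|P_1|)\le2\|\varrho\|_\infty\theta$. Removing the variables one at a time, we get $\mathbb P(|P|<\theta^{|N|})\le C\theta$.

By (a) and Assumption 1, for $\theta\le1$ all entries of $Q$ have modulus at most $1/\theta$, except with probability $C\theta^{\min\{\alpha,1\}}$. In that case $|\det Q|\le C\theta^{-|B|}$. Hence
$$\mathbb P\big(|G_\zeta(x,y)|<c\,\theta^{|N|+|B|}\big)\le C\theta^{\min\{\alpha,1\}},$$
which proves (b). ∎

By Fatou's lemma both bounds hold for $G_E$. Part (b), Theorem 1.4(c) and induction along a path show that almost surely $G_E(x,y)\ne0$ for all $x,y$. Thus $T$ is finite and symmetric, and
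$$\mathbb P(T(x,y)<-t)\le Ce^{-t}\ \text{ for all }x,y,\qquad\mathbb P(T(x,y)>t)\le Ce^{-ct}\ \text{ for }x\sim y.\tag{4.1}$$

### 4.2 Chains

Let $\beta=2d+1$ and
$$\Theta_y=\sup_{x,z}\Big(T(x,z)-T(x,y)-T(y,z)-\beta\log\big(2+|x-y|+|y-z|\big)\Big)^+ .$$
By Theorem 1.4(c) and a union bound over $x$ and $z$,
$$\mathbb P(\Theta_y>t)\le Ce^{-t}.\tag{4.2}$$
By definition, for all $x,y,z$,
$$T(x,z)\le T(x,y)+T(y,z)+\Theta_y+\beta\log\big(2+|x-y|+|y-z|\big).\tag{4.3}$$
The fields $T$ and $\Theta$ are translation-covariant functions of an i.i.d. field. They are therefore stationary and ergodic under every non-zero translation.

The errors in (4.3) stay small along a chain if its pieces are joined in a balanced order.

**Lemma 4.2.** *If $k\ge1$ and $\sum_{i=1}^k|x_i-x_{i-1}|\le n$, then*
$$T(x_0,x_k)\le\sum_{i=1}^kT(x_{i-1},x_i)+\sum_{i=1}^{k-1}\Theta_{x_i}+4\beta k\log(2+n/k).$$

*Proof.* We proceed in rounds. In each round we join consecutive pieces in pairs using (4.3), leaving at most one piece unpaired. Every interior index is used exactly once as a middle point.

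Round $j$ contains at most $2^{1-j}k$ joins, and the lengths involved add up to at most $n$. The logarithm is concave and $s\mapsto s\log(2+n/s)$ is increasing. So the logarithmic errors of round $j$ total at most
$$\beta\,2^{1-j}k\log\big(2+2^{j-1}n/k\big)\le\beta\,2^{1-j}k\big((j-1)\log2+\log(2+n/k)\big).$$
Summing over $j\ge1$ gives the claim. ∎

The next estimate allows us to pass from rays to the whole lattice. It is in the spirit of Boivin's treatment of stationary first-passage percolation [Boi90].

**Lemma 4.3.** *Almost surely, for all large $n$ and all distinct $x,y\in[-n,n]^d\cap\mathbb Z^d$,*
$$T(x,y)\le C\sqrt{n\,|x-y|}.$$

*Proof.* Give the edge $e=\{v,v'\}$ the length
$$t_e=T(v,v')^++\Theta_v+\Theta_{v'}+4\beta\log3,$$
and let $D$ be the associated path metric. Lemma 4.2, applied to nearest-neighbour paths, gives $T(x,y)\le D(x,y)$ for $x\ne y$.

The function $D(x,\cdot)$ changes by at most $t_e$ across $e$. Apply Morrey's inequality with exponent $2d$ to its multilinear interpolation on the cube. This gives, with a constant depending only on $d$,
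$$D(x,y)\le C|x-y|^{1/2}\Big(\sum_{e\subset[-n,n]^d}t_e^{2d}\Big)^{1/(2d)}.$$
By (4.1) and (4.2), $t_e$ has all moments. The multiparameter ergodic theorem then bounds the sum by $Cn^d$ for all large $n$. ∎

### 4.3 Convergence along rays and the shape

**Lemma 4.4.** *For every $x\in\mathbb Z^d\setminus\{0\}$, the ratio $T(0,nx)/n$ converges almost surely to a constant $\gamma_E(x)\in[0,\infty)$.*

*Proof.* We follow Steele's proof of Kingman's theorem [Ste89], using mostly long pieces so that the errors are negligible. Write $t(i,j)=T(ix,jx)$ and $\gamma=\liminf_nt(0,n)/n$.

By (4.3), $|t(0,n)-t(1,n)|=O(\log n)$. So $\gamma$ is invariant under translation by $x$, and hence constant. It is non-negative by (4.1) and the Borel–Cantelli lemma, and finite by Lemma 4.3.

Fix $\varepsilon>0$ and integers $1\le r\le R$. Call $i$ *good* if $t(i,i+l)\le(\gamma+\varepsilon)l$ for some $l\in[r,R]$. For fixed $r$, the probability $q$ that $0$ is not good tends to zero as $R\to\infty$.

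Build a chain from $0$ to $n$ as follows. From a good $i\le n-R$, jump to $i+l$ with such an $l$. From any other $i$, go to $i+1$. By Birkhoff's theorem, the number $k$ of steps satisfies
$$\limsup_{n\to\infty}k/n\le\theta:=1/r+q.$$

Let $W_i=t(i,i+1)^++\Theta_{ix}$, which is integrable. The jumps from good points cost at most $(\gamma+\varepsilon)n$. For any $M>0$, the other steps and the terms $\Theta$ in Lemma 4.2 together cost at most $Mk+\sum_{i<n}W_i\mathbb 1\{W_i>M\}$. Therefore, almost surely,
$$\limsup_{n\to\infty}\frac{t(0,n)}n\le\gamma+\varepsilon+M\theta+\mathbb E[W_0;W_0>M]+4\beta\theta\log(2+|x|/\theta).$$
Let $R\to\infty$, $r\to\infty$, $M\to\infty$ and $\varepsilon\to0$, in this order. ∎

*Proof of Theorem 1.1.* Put $\gamma_E(0)=0$. Then $\gamma_E(kx)=k\gamma_E(x)$ for $k\in\mathbb N$, and $\gamma_E$ is invariant under permutations and sign changes of the coordinates.

The variable $T(nx,nx+ny)$ has the law of $T(0,ny)$. Dividing (4.3) by $n$ and taking limits in probability thus gives $\gamma_E(x+y)\le\gamma_E(x)+\gamma_E(y)$. So $\gamma_E$ extends to a seminorm on $\mathbb R^d$. Its kernel is a subspace invariant under the lattice symmetries, and is therefore $\{0\}$ or $\mathbb R^d$.

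Fix a large integer $q$. For $x$ with $n=|x|$ large, put $j=\lfloor n/q\rfloor$ and choose $y\in\mathbb Z^d$ with $|x-jy|\le dj$. These $y$ are non-zero and range over a finite set depending only on $q$. By Lemma 4.4,
$$|T(0,jy)-\gamma_E(x)|\le Cn/q+o(n).$$
By (4.2) and the Borel–Cantelli lemma, $\max_{|v|\le2n}\Theta_v=O(\log n)$. Using (4.3) in both directions and Lemma 4.3, we get
$$|T(0,x)-T(0,jy)|\le Cn/\sqrt q+O(\log n).$$
Letting $n\to\infty$ and then $q\to\infty$ proves the theorem. ∎

## 5 Proof of Theorem 1.2

We transfer Theorem 1.1 from almost every energy to the eigenvalues by spectral averaging, as in [SW86].

Fix $y\in\mathbb Z^d$. Let $\mu_y^v$ be the spectral measure of $\delta_y$ when $V_y=v$ and the other potentials are held fixed. The averaging formula [SW86, AW15] states that
$$\int_{\mathbb R}\mu_y^v(I)\,dv=\operatorname{Leb}(I)\qquad\text{for every Borel set }I.\tag{5.1}$$

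By (3.2), the ratio $a_\zeta(x)=G_\zeta(x,y)/G_\zeta(y,y)$ does not depend on $V_y$. Let $\mathcal S_y$ be the set of admissible $E$ with the following properties:

1. $E$ is not an eigenvalue of $H^{\mathbb Z^d\setminus\{y\}}$.
2. For every $x$, the limit $a_E(x)=\lim_{\eta\downarrow0}a_{E+i\eta}(x)$ exists in $\mathbb C\setminus\{0\}$.
3. $\log|a_E(x)|=-\gamma_E(x)+o(|x|)$ as $|x|\to\infty$.

These conditions are jointly measurable in $E$ and the potential, and they do not involve $V_y$. Condition 1 excludes only countably many energies. By Theorem 1.1, translated to $y$, and the non-vanishing of $G_E$, conditions 2 and 3 hold almost surely for each admissible $E$.

By Fubini's theorem, the complement of $\mathcal S_y$ is almost surely Lebesgue-null. Since $V_y$ has a density, (5.1) shows that almost surely the spectral measure of $\delta_y$ gives it no mass. We work on the event where this holds for every $y$.

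Let $H\psi=E\psi$ with $0\ne\psi\in\ell^2$, and choose $y$ with $\psi(y)\ne0$. The spectral measure of $\delta_y$ has an atom at $E$, so $E\in\mathcal S_y$.

If the eigenspace had dimension at least two, it would contain a non-zero function vanishing at $y$. That function would be an eigenfunction of $H^{\mathbb Z^d\setminus\{y\}}$, contradicting condition 1. So the eigenspace is spanned by $\psi$.

As $\eta\downarrow0$, the operator $-i\eta(H-E-i\eta)^{-1}$ converges strongly to the projection onto this eigenspace. Hence $a_E(x)=\psi(x)/\psi(y)$, and conditions 2 and 3 give the theorem. ∎

## 6 Proof of Theorem 1.3

*Proof of (a).* This is the argument of [Ham74] used in [BCC26, Section 5]. We spell it out because our error term is larger.

By Theorem 1.4(a),
$$\mathbb E\tau_{n+r}\le\mathbb E\tau_n+\mathbb E\tau_r+C(n+r)^{17/18}.$$
The theorem of de Bruijn and Erdős [dBE52] says that $a_n/n$ has a limit in $[-\infty,\infty)$ if $a_{n+r}\le a_n+a_r+\varphi(n+r)$ with $\varphi$ increasing and $\sum_n\varphi(n)/n^2<\infty$. So $\mathbb E\tau_n/n$ converges to some $\kappa\ge0$.

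Let $s_n=\mathbb E\tau_n^2/n^2$, a bounded sequence. Squaring the inequality in Theorem 1.4(a) with $r=n$ and using independence, we get
$$s_{2n}\le s_n-\frac{\operatorname{Var}\tau_n}{2n^2}+Cn^{-1/18}.$$
For each $m$, the variances of $\tau_n/n$ are therefore summable along $n=m2^k$. By Chebyshev's inequality and the Borel–Cantelli lemma, $\tau_n/n\to\kappa$ almost surely along all these sequences.

Given $q\in\mathbb N$, every large $n$ lies in an interval $[m2^k,(m+1)2^k)$ with $q\le m<2q$. As $\tau_n$ is monotone and $q$ is arbitrary, $\tau_n/n\to\kappa$ almost surely. This is the first claim, with $f=\log(dK)-\kappa$.

Finally, $|S_n|\le K(n+1)^dM_n$. By (3.1) and Lemma 3.1, $|S_n|\ge\frac\delta2e^{-n^{2/3}}M_n$ with probability tending to one. This gives the second claim. ∎

*Proof of (b).* We show that the best mean rate seen at one large scale is attained, with high probability, at all much larger scales.

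Iterating Theorem 1.4(b) gives the following. Let $x^1,\dots,x^k\in\mathbb N_0^d\setminus\{0\}$, $\ell\ge\ell_0$ and $z=\sum_ix^i+2(k-1)\ell\mathbf 1$. With probability at least $1-k\ell^{-1/4}$,
$$\log|Z(0,z)|\ge\sum_{i=1}^k\log|Z^i|-3k\ell\log^3\ell,\tag{6.1}$$
where $Z^i$ is a translate of $Z(0,x^i)$. The $Z^i$ use disjoint levels, so they are independent.

Fix $\xi\in(0,\infty)^d$ with $|\xi|=1$. Constants may now depend on $\xi$. Let
$$\mathcal C=\big\{x\in\mathbb N^d:\min_ix_i\ge\tfrac12|x|\min_i\xi_i\big\}.$$
Put $b=1+\log K$ and $Y(x)=\max\{\log|Z(0,x)|,-b|x|\}$, so that $|Y(x)|\le C|x|$.

For large $x\in\mathcal C$, apply (6.1) with $k=d$, $\ell=\lfloor|x|^{1/2}\rfloor$ and $x^i$ a positive multiple of $e_i$. Each such piece consists of a single path, so $|Z^i|\ge K^{-|x^i|}$. It follows that
$$\mathbb P\big(Y(x)\ne\log|Z(0,x)|\big)\le C|x|^{-1/8},\qquad x\in\mathcal C.\tag{6.2}$$
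Define
$$g(\xi)=\limsup_{|x|\to\infty,\ x/|x|\to\xi}\frac{\mathbb EY(x)}{|x|}.$$

Starting from a large $x_0\in\mathcal C$, set $x_{j+1}=2x_j+2\lfloor|x_j|^{1/2}\rfloor\mathbf 1$. These points remain in $\mathcal C$. By (6.1) with $k=2$ and (6.2),
$$\frac{\mathbb EY(x_{j+1})}{|x_{j+1}|}\ge\frac{\mathbb EY(x_j)}{|x_j|}-C|x_j|^{-1/8},\qquad\Big|\frac{x_{j+1}}{|x_{j+1}|}-\frac{x_j}{|x_j|}\Big|\le C|x_j|^{-1/2}.$$
The errors decrease geometrically in $j$. Given a small $\varepsilon>0$, we can thus choose $x_0$ so that for all $j$,
$$\mathbb EY(x_j)\ge(g(\xi)-\varepsilon)|x_j|,\qquad\big|x_j/|x_j|-\xi\big|\le\varepsilon^2,\qquad2|x_j|\le|x_{j+1}|\le3|x_j|.$$

Now let $|z|\to\infty$ with $z/|z|\to\xi$. Choose $j$ with $\varepsilon|z|\le|x_j|\le3\varepsilon|z|$, and put $k=\lfloor|z|/|x_j|\rfloor-1$ and $\ell=\lfloor|z|^{1/2}\rfloor$. Note that $k\le1/\varepsilon$. The remainder is
$$z-kx_j-2k\ell\mathbf 1=\big(|z|-k|x_j|\big)\xi+O(\varepsilon^2|z|),$$
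and the coefficient of $\xi$ lies in $[\varepsilon|z|,6\varepsilon|z|]$. So the remainder belongs to $\mathcal C$ if $\varepsilon$ is small and $z$ is large.

Apply (6.1) to $k$ pieces equal to $x_j$ followed by the remainder, and use (6.2) for each piece. With probability tending to one,
$$Y(z)\ge\sum_{i=1}^kY^i-C\varepsilon|z|,$$
where the $Y^i$ are independent copies of $Y(x_j)$. Their sum has mean at least $(g(\xi)-C\varepsilon)|z|$ and variance at most $C\varepsilon|z|^2$. By Chebyshev's inequality,
$$\limsup\ \mathbb P\big(Y(z)/|z|<g(\xi)-C\varepsilon-\varepsilon^{1/3}\big)\le C\varepsilon^{1/3}.$$

As $\varepsilon$ is arbitrary, $\mathbb P(Y(z)/|z|<g(\xi)-\eta)\to0$ for every $\eta>0$. The variables $Y(z)/|z|$ are bounded, and the upper limit of their means is at most $g(\xi)$. They therefore converge to $g(\xi)$ in probability. By (6.2), so does $|z|^{-1}\log|Z(0,z)|$.

Extend $g$ to $(0,\infty)^d$ by homogeneity. Taking limits in probability in (6.1) with $k=2$ gives $g(\xi+\xi')\ge g(\xi)+g(\xi')$. Hence $g$ is concave. ∎

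## 7 Discussion and outlook

### 7.1 Singular potentials

Theorems 1.1 and 1.2 use the density of $V_0$, and we do not prove them for Bernoulli potentials. Section 2 handles atoms by exposing the weights level by level. The Green's function has no such order, since each of its values depends on the whole potential. An undirected version of Proposition 2.3 would be a form of unique continuation, related to that of [DS20].

In Theorem 1.3(b), the failure probabilities supplied by Lemma 3.1 are not summable. Almost sure convergence there remains open.

### 7.2 Dependence on the energy

Theorem 1.2 shows that an eigenfunction decays exponentially either in all directions or along no sequence at all, according to whether $\gamma_E$ is a norm or zero. It does not decide which case occurs at weak disorder. Our argument also gives no continuity of $E\mapsto\gamma_E$.

### 7.3 Strips and fluctuations

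Now that the rate is known to exist, two predictions can be stated precisely.

- Does the smallest positive Lyapunov exponent of the strip $\mathbb Z\times(\mathbb Z/W\mathbb Z)^{d-1}$ converge to $\gamma_E(e_1)$ as $W\to\infty$? Finite-size scaling computations [KM93] assume this.
- For $d=2$ and $\gamma_E\not\equiv0$, is $\log|G_E(0,x)|+\gamma_E(x)$ of order $|x|^{1/3}$, as the simulations in [SOP07] indicate?

## References

[AM93] M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. *Comm. Math. Phys.* 157 (1993).

[AW15] M. Aizenman and S. Warzel. *Random Operators: Disorder Effects on Quantum Spectra and Dynamics.* American Mathematical Society, 2015.

[BCC26] M. Birkner, A. Callegaro and J. Černý. Linear spreading speed in non-monotone population models. arXiv:2607.08914 (2026).

[Boi90] D. Boivin. First passage percolation: the stationary case. *Probab. Theory Related Fields* 86 (1990).

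[BK05] J. Bourgain and C. Kenig. On localization in the continuous Anderson–Bernoulli model in higher dimension. *Invent. Math.* 161 (2005).

[dBE52] N. G. de Bruijn and P. Erdős. Some linear and some quadratic recursion formulas II. *Indag. Math.* 14 (1952).

[CSY03] F. Comets, T. Shiga and N. Yoshida. Directed polymers in a random environment: path localization and strong disorder. *Bernoulli* 9 (2003).

[CS83] W. Craig and B. Simon. Subharmonicity of the Lyaponov index. *Duke Math. J.* 50 (1983).

[DES93] B. Derrida, M. R. Evans and E. R. Speer. Mean field theory of directed polymers with random complex weights. *Comm. Math. Phys.* 156 (1993).

[DS20] J. Ding and C. Smart. Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice. *Invent. Math.* 219 (2020).

[FS83] J. Fröhlich and T. Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. *Comm. Math. Phys.* 88 (1983).

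[GS22] I. Goldsheid and S. Sodin. Lower bounds on Anderson-localised eigenfunctions on a strip. *Comm. Math. Phys.* 392 (2022).

[Ham74] J. M. Hammersley. Postulates for subadditive processes. *Ann. Probab.* 2 (1974).

[Kin73] J. F. C. Kingman. Subadditive ergodic theory. *Ann. Probab.* 1 (1973).

[Kle70] D. J. Kleitman. On a lemma of Littlewood and Offord on the distributions of linear combinations of vectors. *Adv. Math.* 5 (1970).

[KM93] B. Kramer and A. MacKinnon. Localization: theory and experiment. *Rep. Prog. Phys.* 56 (1993).

[MK92] E. Medina and M. Kardar. Quantum interference effects for strongly localized electrons. *Phys. Rev. B* 46 (1992).

[NSS85] V. L. Nguyen, B. Z. Spivak and B. I. Shklovskii. Tunnel hopping in disordered systems. *Sov. Phys. JETP* 62 (1985).

[SW86] B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. *Comm. Pure Appl. Math.* 39 (1986).

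[SOP07] A. M. Somoza, M. Ortuño and J. Prior. Universal distribution functions in two-dimensional localized systems. *Phys. Rev. Lett.* 99 (2007).

[Ste89] J. M. Steele. Kingman's subadditive ergodic theorem. *Ann. Inst. H. Poincaré Probab. Statist.* 25 (1989).

[Zer98] M. P. W. Zerner. Directional decay of the Green's function for a random nonnegative potential on $\mathbb Z^d$. *Ann. Appl. Probab.* 8 (1998).
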